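\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bV}{\mathbb V}
\newcommand{\one}{\mathbf 1}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cSt}{\check{\mathrm{St}}}
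\newcommand{\bSt}{\mathbf{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\hP}{\widehat\Phi}

\title{The fusion category of degenerate minimal models:
principal $\cW$--algebras at positive rational level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the fusion of the degenerate (Kac) modules for the principal
$\cW$--algebra of a simple Lie algebra at positive rational shifted level.
Modulo the modules killed by the minimal ideal, the category they generate is
the product of the representation categories of two Langlands dual quantum
groups at roots of unity, glued along quantum Frobenius. The fusion ring
follows. The level is restricted only by the range of the Kazhdan--Lusztig
equivalence, so in type $A$ it is arbitrary.
\end{abstract}

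\section{Introduction}

Milas showed that the degenerate Virasoro modules at $c=1$ fuse like
${\mathfrak{sl}}_2$--modules \cite{M1}, and that the degenerate Neveu--Schwarz
modules at $c=\frac32$ fuse like ${\mathfrak{osp}}(1|2)$--modules \cite{M2}. In
\cite{M2} he asked for the tensor category behind the fusion ring. These models
are the case $p=q$ of families indexed by a positive rational number $p/q$. For
other values the modules are no longer semisimple, and usually the vertex
algebra is not simple and its tensor category is not rigid. We find the
underlying rigid category for the Virasoro family and for its analogues of all
ranks.

Let $\cW$ be the universal principal $\cW$--algebra of a simple Lie algebra $\g$
at shifted level $\kappa\in\mathbb Q_{>0}$. It has two families of Kac modules,
$T_\lambda$ and $\check T_\mu$, indexed by the dominant weights of $\g$ and of
its Langlands dual $\check\g$. Let $\cK$ be the category of subquotients of
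finite direct sums of fusion products of Kac modules. We prove (see Theorem
\ref{main}) that $\cW$ has a unique minimal nonzero ideal $I$, and that
\[
\cK\big/\{X : IX=0\}\ \simeq\
\mathrm{Rep}\,U_\zeta(\g)\ \boxtimes_{\Fr}\ \mathrm{Rep}\,U_{\check\zeta}(\check\g),
\]
compatibly with fusion and braiding. The two factors are Lusztig's quantum
groups at roots of unity. They are glued along their common Frobenius
subcategory, and the braiding is twisted by a bicharacter. Kac modules go to
dual Weyl modules. If $\cW$ is simple, no quotient is needed. The fusion ring is
the subring of $\mathbb Z[P+\kappa P^\vee]$ generated by the Weyl group
invariants in $\mathbb Z[P]$ and in $\mathbb Z[\kappa P^\vee]$ (Corollary
\ref{ring}).

We assume that the Kazhdan--Lusztig equivalence holds for $\g$ and $\check\g$ at
the opposite, negative, levels (Definition \ref{good}). This is no restriction
in type $A$. In other types it excludes only those $\kappa$ with a small
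numerator or denominator.

At irrational level the category is semisimple, and it was determined in
\cite{CJ}, \cite{CDN} and, for all $\g$, by Arakawa and Li \cite{AL}. To our
knowledge, at rational level such descriptions were available only in rank one.
See \cite{MY1}, \cite{GN} for $c=c_{p,1}$; \cite{MS}, \cite{MY2}, \cite{X} for
Kac modules and tilting functors at $c=c_{p,q}$; and \cite{CM} for $c=\frac32$.
The picture of two quantum groups, and the idea of discarding the minimal
models, come from work on the $(p,q)$ triplet algebras \cite{FGST}, \cite{GRW},
\cite{TW}.

In Section 4 we construct tensor functors from quantum tilting modules to
$\cW$--modules. There we borrow from \cite{AL} the reduction of intertwining
operators and the use of Whittaker coinvariants. We also use the duality between
opposite levels \cite{AG}, \cite{Z}, which Flake and Gruber \cite{FG} used to
define a monoidal structure at positive level. In Section 5 we show that the two
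Steinberg modules fuse to a simple module, which is projective in $\cK$. In
Section 6 the whole category is recovered from this one module.

\section{Quantum groups and the category $\cQ$}

Let $\g$ have rank $r$, Weyl group $W$ and lacing number $m$. We identify $\h$
with $\h^*$ by the invariant form for which long roots have square length $2$.
The symbols $P,Q,\rho$ and $P^\vee,Q^\vee,\rho^\vee$ have their usual meaning,
$E_\lambda$ is the simple $\g$--module of highest weight $\lambda\in P_+$, and
$\lambda^*=-w_0\lambda$. Fix $\kappa\in\mathbb Q_{>0}$ and put
$\check\kappa=1/(m\kappa)$. A check always refers to the pair
$(\check\g,\check\kappa)$, whose weight lattice is $P^\vee$.

For a root $\alpha$ write $2\kappa/(\alpha,\alpha)=\ell_\alpha/\check\ell_\alpha$
in lowest terms. The vectors
$\alpha^\sharp=\ell_\alpha\alpha=\kappa\check\ell_\alpha\alpha^\vee$ form a root
system with Weyl group $W$ and weight lattice
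\[
\Lambda=P\cap\kappa P^\vee .
\]
Let $\rho^\sharp$ be its Weyl vector, and $E^\sharp_\nu$, $\nu\in\Lambda_+$, the
corresponding simple modules.

Let $\cU$ be the braided category of finite--dimensional $P$--graded modules for
Lusztig's quantum group of $\g$ at $\zeta=e^{\pi i/\kappa}$. Thus
$\zeta^{(\alpha,\alpha)}$ has order $\ell_\alpha$. Its simple and dual Weyl
modules are $L(\lambda)$ and $\nabla(\lambda)$. We use the following facts
(\cite{L2}, \cite{APW}, \cite{Pa}, and \cite{N1}, \cite{N2} for roots of unity of
arbitrary order).
\begin{itemize}
\item[(Q1)] Modules with a $\nabla$--filtration are closed under tensor products.
Each of them is a quotient of a tilting module by a $\nabla$--filtered submodule.
Projective modules are injective and tilting.
\item[(Q2)] For $\nu\in\Lambda_+$ the module $D_\nu=L(\nu)$ has the character of
$E^\sharp_\nu$, and its monodromy with any simple module is a scalar. Direct sums
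of the $D_\nu$ form a tensor subcategory $\Fr$. Every dominant weight is uniquely
$\lambda+\nu$ with $\nu\in\Lambda_+$ and $\lambda$ {\em restricted}, i.e.,
$0\le(\lambda,\alpha^\vee)<\ell_\alpha$ for all simple $\alpha$. Then
$L(\lambda+\nu)\cong L(\lambda)\otimes D_\nu$.
\item[(Q3)] The {\em Steinberg modules}
$\St_\nu=\nabla(\rho^\sharp+\nu-\rho)$, $\nu\in\Lambda_+$, are simple and
projective. The module $\St=\St_0$ is self--dual, and
$\St_\nu\cong\St\otimes D_\nu$.
\end{itemize}
In $\check\cU$ we put $\check D_\nu=\check L(\nu/\kappa)$ and
$\cSt_\nu=\cSt\otimes\check D_\nu$. The highest weight of $\cSt_\nu$ is
$(\rho^\sharp+\nu)/\kappa-\rho^\vee$.

Let $\cE$ be the Deligne product of $\cU$ and $\check\cU$. We write $M\odot N$
for external products, and $\bSt=\St\odot\cSt$. An object of $\cE$ is {\em
tilting} if it is a finite sum of external products of tilting modules. We
multiply the braiding of $M\odot N$ with $M'\odot N'$ by
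\begin{equation}\label{bichar}
e^{-2\pi i(\lambda,\mu')}
\end{equation}
when the weights of $M$ lie in $\lambda+Q$ and those of $N'$ in $\mu'+Q^\vee$.

Let $\iota:\Fr\to\check\Fr$ be a braided tensor equivalence with
$\iota(D_\nu)=\check D_{\nu^*}$; we construct one in Lemma \ref{algebra}. The
right adjoint of the tensor functor $M\odot N\mapsto\iota(M)\otimes N$ sends the
unit to an algebra
\[
\cA_\iota=\bigoplus_{\nu\in\Lambda_+}D_\nu\odot\check D_\nu
\]
in the ind--completion of $\cE$. The relative Deligne product
$\cQ=\cU\boxtimes_{\Fr}\check\cU$ is the category of finitely generated
$\cA_\iota$--modules. In $\cQ$ the free modules on $D_\nu\odot\one$ and
$\one\odot\check D_{\nu^*}$ are isomorphic.

\begin{lemma}\label{simples}
Every object of $\cQ$ has finite length. The simple objects are the pairwise
non--isomorphic modules
\[
L_{\lambda,\mu}=\cA_\iota\otimes(L(\lambda)\odot\check L(\mu)),\qquad
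\lambda\in P_+,\quad \mu\in P^\vee_+\ \mbox{restricted}.
\]
For every $M\in\cQ$, the module $M\otimes\bSt$ is projective.
\end{lemma}
\pf By (Q2), the free module on a simple object $L(\lambda)\odot\check L(\mu')$
is a finite sum of modules $L_{\lambda',\mu}$, where $\mu$ is the restricted part
of $\mu'$. As an ind--object of $\cE$,
\[
L_{\lambda,\mu}=\bigoplus_\nu(D_\nu\otimes L(\lambda))\odot\check L(\mu+\nu/\kappa)
\]
is semisimple. So a nonzero submodule receives a nonzero map from some
$L_{\lambda',\mu}$, and contains $L(\lambda')\odot\check L(\mu)$. The only simple
subobject with restricted second label is $L(\lambda)\odot\check L(\mu)$, and it
generates. This proves the first two claims. Finally, $M\otimes\bSt$ is an
iterated extension of free modules on projective objects.
\epf

\section{Principal $\cW$--algebras and their Kac modules}

\subsection{Notation}

Modules are grading--restricted generalized modules, and
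$\ch X=\sum_h\dim X_{[h]}\,x^h$. For a $V$--module $X$ put $\overline X=X/C_1(X)$,
where $C_1(X)$ is spanned by the vectors $a_{(-1)}v$ with $a$ of positive weight.
We call $X$ {\em cofinite} if $\dim\overline X<\infty$. The graded module of $X$
for Li's filtration is generated over $\mathrm{gr}\,V$ by a copy of $\overline X$
\cite{Li}. Hence, coefficientwise,
\begin{equation}\label{bound}
\ch X\le\ch V\cdot\ch\overline X .
\end{equation}
We call $X$ {\em free} if equality holds.

Let $V^\kappa$ be the universal affine vertex operator algebra of $\g$ at level
$\kappa-h^\vee$, with Weyl modules $\bV_\kappa(\lambda)$. Modules with a finite
Weyl filtration are free. Let $f$ be the principal nilpotent element and
$\chi=(f,\cdot)$. For a $V^\kappa$--module $M$, let $C(M)$ be the tensor product
of $M$ with the Fock space of the ghosts $\psi_\alpha,\psi^*_\alpha$, $\alpha>0$.
The differential $\mathsf d$ is the zero mode of
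$\sum(e_\alpha-\chi(e_\alpha))\psi^*_\alpha$ plus a cubic ghost term. The
conformal grading is shifted by $-\rho^\vee$. Write $H(M)$ for the zeroth
cohomology, and put
\[
\cW=H(V^\kappa),\qquad T_\lambda=H(\bV_\kappa(\lambda)).
\]
The other cohomology groups of Weyl modules vanish \cite[Theorem 2.1]{AF}, so $H$
is exact on Weyl--filtered modules. The algebra $\cW$ is freely generated, and
\[
\ch\cW=\prod_{\alpha>0}(1-x^{(\rho,\alpha^\vee)})\prod_{n\ge1}(1-x^n)^{-r}.
\]

The Miura map embeds $\cW$ in a Heisenberg algebra with Fock modules $\pi_\beta$.
Feigin--Frenkel duality \cite{FF}, \cite{AFO} identifies $\check\cW$ with $\cW$
and $\check\pi_\mu$ with $\pi_{-\kappa\mu}$. So we also have $\cW$--modules
$\check T_\mu$, $\mu\in P^\vee_+$. We call $T_\lambda$ and $\check T_\mu$ the
{\em Kac modules}.

Zhu's algebra of $\cW$ is $\mathbb C[\h^*]^W$. Let $\bM(\gamma)$ and
$\bL(\gamma)$ be the Verma module and the simple module of highest weight
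$\gamma\in\h^*/W$. We normalize so that the top vector of $\pi_\beta$ has highest
weight $\gamma_0+\beta$, where $\gamma_0=\rho-\kappa\rho^\vee$. The lowest
conformal weight of $\bM(\gamma)$ is $(|\gamma|^2-|\gamma_0|^2)/2\kappa$. Under
duality $\gamma=-\kappa\check\gamma$. Thus every statement below has a dual form,
in which $P$ and $\kappa P^\vee$ change places.

\subsection{Highest weight modules}

Arakawa \cite{A1} constructed an exact functor from the affine category
$\mathcal O$ to $\cW$--modules. It sends a Verma module whose $\rho$--shifted
highest weight has finite part $\gamma$ to $\bM(\gamma)$. It sends the simple
quotient to $\bL(\gamma)$ if $\gamma$ is antidominant, and to zero otherwise. By
the Kac--Kazhdan linkage principle, if $\bL(\gamma')$ is a subquotient of
$\bM(\gamma)$, then
\begin{equation}\label{link}
\gamma'\in W\gamma+Q\qquad\mbox{and}\qquad\gamma'\in W\gamma+\kappa Q^\vee .
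\end{equation}

\begin{proposition}\label{rank}
For $\nu\in\Lambda_+$,
\[
\lim_{x\to1^-}\frac{\ch\bL(\nu)}{\ch\cW}=\dim\St_\nu\cdot\dim\cSt .
\]
\end{proposition}
\pf Consider an affine weight whose shifted finite part is $\beta\in\Lambda$. Its
integral Weyl group is generated by the reflections
$\beta\mapsto s_\alpha\beta+j\alpha^\sharp$, $j\in\mathbb Z$. This is the affine
Weyl group of the roots $\alpha^\sharp$, and $\beta$ is a special point. By the
Kazhdan--Lusztig formula at positive level \cite{KT} and Arakawa's theorem,
\[
[\bM(\beta):\bL(\nu)]=P_{n_\beta,n_\nu}(1).
\]
Here $n_\beta$ is the longest element in the double coset of $\beta$ in
$W\ltimes\Lambda$. By Lusztig's theorem \cite{L1}, this is the multiplicity of
the weight $\beta$ in $E^\sharp_\nu$. Weyl's character formula inverts this
matrix:
\[
\ch\bL(\nu)=\sum_{w\in W}\det(w)\,\ch\bM(w(\nu+\rho^\sharp)-\rho^\sharp).
\]
By the denominator identity, the right side is a power of $x$ times
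\[
\prod_{\alpha>0}\bigl(1-x^{\check\ell_\alpha(\nu+\rho^\sharp,\alpha^\vee)}\bigr)
\prod_{n\ge1}(1-x^n)^{-r}.
\]
So the limit is $\dim\St_\nu\prod_{\alpha>0}\check\ell_\alpha$. Weyl's dimension
formula gives $\dim\cSt=\prod_{\alpha>0}\check\ell_\alpha$, because root systems
with the same Weyl group have the same multiset of heights.
\epf

\begin{lemma}\label{class}
Let $\bL(\gamma)$ be a subquotient of $T_\lambda$. Then
$\gamma\in\kappa P^\vee$ if and only if $\lambda+\rho\in\Lambda$.
\end{lemma}
\pf At irrational level, $T_\lambda$ has a resolution by the Fock modules
$\pi_{w(\lambda+\rho)-\rho}$, $w\in W$ \cite{AF}. Take a product of modes of total
degree zero. Its trace on a graded piece of $T_\lambda$, of a Fock module or of a
Verma module depends algebraically on $\kappa\ne0$ and on the highest weight.
Fock and Verma modules are generically isomorphic, so they have the same traces.
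Hence at every level the traces on $T_\lambda$ are the alternating sums of those
on the modules $\bM(w(\lambda+\rho)-\kappa\rho^\vee)$. Traces determine
composition multiplicities, so $\bL(\gamma)$ occurs in one of these Verma
modules. Now use (\ref{link}).
\epf

\subsection{Whittaker coinvariants}

Let $\Wh(M)$ be the quotient of $M$ by the images of the operators
$a_{(-n)}-\delta_{n,1}\chi(a)$, $a\in\g$, $n\ge1$. This functor is exact on
Weyl--filtered modules, and $\Wh(\bV_\kappa(\lambda))=E_\lambda$. Define
$\tau:C(M)\to\Wh(M)$ by taking the coefficient of the ghost vacuum. It preserves
the shifted grading. For $M=V^\kappa$ denote it by
$\varepsilon:C(V^\kappa)\to\mathbb C$. The formula for the modes of a normally
ordered product gives, by induction, for $a,b\in C(V^\kappa)$ and $n\ge1$,
\begin{equation}\label{tau}
\tau\,a_{(-n)}=\delta_{n,1}\varepsilon(a)\tau,\qquad
\tau\,(a_{(-1)}b)_{(0)}=\varepsilon(a)\tau\,b_{(0)}\pm\varepsilon(b)\tau\,a_{(0)} .
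\end{equation}
Each term of the BRST current is a product of two factors killed by
$\varepsilon$, so $\tau\mathsf d=0$. Also, $\varepsilon$ vanishes in positive
weight. Thus $\tau$ induces a map $\overline{H(M)}\to\Wh(M)$.

\begin{lemma}\label{free}
If $M$ is Weyl--filtered, then $H(M)$ is free and
$\overline{H(M)}\cong\Wh(M)$. There is a homomorphism $T_\lambda\to\pi_\lambda$
whose image contains the top vector.
\end{lemma}
\pf Let $M=\bV_\kappa(\lambda)$. We recall the standard computation
(\cite[\S15.2]{FB}, \cite{AF}). Apply to $E_\lambda$ all monomials in the negative
modes of the $\psi^*_\alpha$ and of the ghost--corrected currents $\hat a$,
$a\in\mathfrak b_-$. They span a subcomplex $C_-(\lambda)$, which is
quasi--isomorphic to $C(M)$, lies in degrees $\ge0$, and has finite--dimensional
conformal weight spaces.

Grade it by the eigenvalues of $\rho^\vee$. The part of $\mathsf d$ containing
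$\chi$ lowers this grading by one, and the rest preserves it. The cohomology of
the former part lies in degree zero. It is freely generated from $E_\lambda$ by
the negative modes of the $\hat a$ with $a$ in the centralizer $\g^f$.

Hence $T_\lambda$ is the kernel of $\mathsf d$ on $C^0_-(\lambda)$, and each
weight vector $v\in E_\lambda$ is the lowest component of a cocycle $\tilde v$ of
the same conformal weight. Likewise, the $\hat a$ for $a$ in a homogeneous basis
of $\g^f$ are the lowest components of free generators of $\cW$. Comparing lowest
components, we get a basis of $T_\lambda$: the ordered monomials in the negative
modes of these generators, applied to the $\tilde v$ for $v$ in a weight basis.
Since $\varepsilon(\hat a)=0$ for $a\in\mathfrak b_-$, we have $\tau(\tilde v)=v$.
This proves the first claim for Weyl modules. The five lemma gives it in general.

The space $C_-^0(\lambda)$ is induced from the $\mathfrak b_-$--module
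$E_\lambda$. Dividing by $\mathfrak n_-$ maps it onto $\pi_\lambda$, compatibly
with the Miura map. The highest weight vector of $E_\lambda$ is a cocycle, and it
goes to the top vector.
\epf

\section{Intertwining operators and tilting modules}

\subsection{Fusion products}

For any vertex operator algebra, the cofinite modules form a braided monoidal
category \cite{H}. Its product $\boxtimes$ is right exact and represents
logarithmic intertwining operators. We write $\cY$ for the canonical operator
into $X\boxtimes Y$. The coefficients of any intertwining operator on two cofinite
modules span a cofinite module \cite{Mi}, and Nahm's inequality holds
(see \cite[Lemma 4.3]{Mc}):
\begin{equation}\label{nahm}
\dim\overline{X\boxtimes Y}\le\dim\overline X\cdot\dim\overline Y .
\end{equation}

\begin{lemma}\label{crit}
Let $X,Y,Z$ be cofinite, with $Z$ free and
$\dim\overline Z=\dim\overline X\cdot\dim\overline Y$. A homomorphism
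$X\boxtimes Y\to Z$ which maps onto $\overline Z$ is an isomorphism.
\end{lemma}
\pf It is surjective, by induction on the weight. By (\ref{nahm}) it identifies
$\overline{X\boxtimes Y}$ with $\overline Z$. So (\ref{bound}) gives
$\ch(X\boxtimes Y)\le\ch Z$.
\epf

\begin{definition}\label{good}
{\em The level $\kappa$ is {\em good} if the Kazhdan--Lusztig theorem holds for
$(\g,-\kappa)$ and for $(\check\g,-\check\kappa)$. For $\g$ this means that the
cofinite $V^{-\kappa}$--modules form a category braided equivalent to that of the
quantum group at $\zeta^{-1}$, with Weyl modules corresponding to Weyl modules.}
\end{definition}

By \cite{KL} and \cite{L3}, every $\kappa$ is good in type $A$. In general
$\kappa$ is good once its numerator and denominator exceed a bound depending only
on $\g$. See \cite{Zh} for the agreement of their tensor product with
$\boxtimes$. From now on $\kappa$ is good.

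\subsection{Passing to the positive level}

\begin{proposition}\label{affine}
There is an exact braided monoidal functor $\Psi$ from $\nabla$--filtered objects
of $\cU$ to cofinite $V^\kappa$--modules, with
$\Psi(\nabla(\lambda))=\bV_\kappa(\lambda)$.
\end{proposition}
\pf Let $G$ be the simply connected group of $\g$, and
$\mathfrak D=\bigoplus_{n\ge0}\mathfrak D_n$ its algebra of chiral differential
operators \cite{AG}, \cite{Z}. We have $\mathfrak D_0=\mathcal O(G)$. The algebra
contains commuting copies of $V^\kappa$ (left) and $V^{-\kappa}$ (right), whose
conformal vectors add up to that of $\mathfrak D$. As a left module it is induced
from $\mathcal O(G[[t]])$, and the right action of $\g[[t]]$ is the natural one on
that factor. Since $\kappa>0$, only finitely many left Weyl modules contribute to
a given left conformal weight. So the joint generalized eigenspaces of the two
operators $L(0)$ are finite--dimensional.

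For a Weyl--filtered $V^{-\kappa}$--module $M$, consider the left module
\[
\Gamma(M)=\Hom_{V^{-\kappa}}(M,\mathfrak D).
\]
As $\mathcal O(G[[t]])$ is an injective $G[[t]]$--module, $\Gamma$ is exact. Also
$\Gamma(\bV_{-\kappa}(\lambda^*))=\bV_\kappa(\lambda)$, with top space given by
matrix coefficients in $\mathcal O(G)$.

Let $\phi\in\Gamma(M)$ and $\phi'\in\Gamma(N)$. Project $Y(\phi(u),1)\phi'(v)$ to
a fixed left conformal weight. As a function of $u\in M$ and $v\in N$, the result
is an intertwining map for the right algebra. It therefore factors through a
unique homomorphism on $M\boxtimes N$, that is, through an element of
$\Gamma(M\boxtimes N)$. As a function of $\phi$ and $\phi'$, these elements form
an intertwining map for the left algebra. We obtain a natural map
$J:\Gamma(M)\boxtimes\Gamma(N)\to\Gamma(M\boxtimes N)$ such that
\begin{equation}\label{J}
\bigl(J\cY(\phi,z)\phi'\bigr)\bigl(\cY(u,z)v\bigr)=Y(\phi(u),z)\phi'(v).
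\end{equation}

Using (\ref{J}) twice, we write a product of two vertex operators of
$\mathfrak D$ as a left product evaluated on a right product, and similarly for
iterates. In a fixed joint eigenspace this is a finite sum of products of
absolutely convergent series, so it may be regrouped by total weight. Product and
iterate agree in $\mathfrak D$ for $z_1>z_2>z_1-z_2>0$. The right product and
iterate correspond under the associator, and their homogeneous components span the
triple fusion product. Hence $J$ is compatible with the associators. Skew--symmetry
in $\mathfrak D$ shows in the same way that $J$ takes the braiding to $\Gamma$ of
the inverse braiding. Compatibility with the unit is clear.

We show that $J$ is an isomorphism. First let $M$ and $N$ be Weyl modules, whose
top spaces have dimensions $a$ and $b$. Let $e:\mathfrak D\to\mathbb C$ be
evaluation at $1\in G$ on $\mathfrak D_0$, and zero in positive degree. It kills
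the images of the negative modes of both currents. So $(\phi,u)\mapsto e(\phi(u))$
pairs $\overline{\Gamma(M\boxtimes N)}$ with $\overline{M\boxtimes N}$. Both have
dimension $ab$, since $M\boxtimes N$ is Weyl--filtered with the classical
multiplicities. For $\phi,\phi',u,v$ in the top spaces, (\ref{J}) gives
\[
e\Bigl(\bigl(J\cY(\phi,1)\phi'\bigr)\bigl(\cY(u,1)v\bigr)\Bigr)
=e(\phi(u))\,e(\phi'(v)).
\]
The right side is a perfect pairing of spaces of dimension $ab$. Therefore $J$
maps onto $\overline{\Gamma(M\boxtimes N)}$, and Lemma \ref{crit} applies. For
Weyl--filtered modules use induction and the five lemma: the source of $J$ is
right exact, and its target is exact.

Finally, duality identifies the opposite of the quantum group category at
$\zeta^{-1}$, equipped with the inverse braiding, with $\cU$. The Weyl module of
highest weight $\lambda^*$ goes to $\nabla(\lambda)$. So $\Gamma$ gives $\Psi$.
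\epf

\subsection{Reduction of intertwining operators}

\begin{proposition}\label{DS}
The functor $F=H\circ\Psi$ is an exact braided monoidal functor from
$\nabla$--filtered objects of $\cU$ to cofinite $\cW$--modules, and
$F(\nabla(\lambda))=T_\lambda$.
\end{proposition}
\pf Tensor an affine intertwining operator with the vertex operator of the ghosts.
The result is an intertwining operator for $C(V^\kappa)$. The zero mode
$\mathsf d$ is a derivation of it, so it descends to cohomology. This gives
$J':H(M)\boxtimes H(N)\to H(M\boxtimes N)$, compatible with the unit and the
braiding.

For associativity we argue as in \cite{AL}. Extend a functional on a weight space
of the cohomology to the corresponding weight space of the complex. Intertwining
operators preserve $\h$--weights, so on given cocycles only finitely many
$\h$--weights contribute, each with a finite--dimensional space. A product or
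iterate of reduced operators is then a finite sum of products of affine and ghost
correlation functions. Hence associativity passes to cohomology.

It remains to see that $J'$ is an isomorphism. As before, we may take
$M=\bV_\kappa(\lambda)$ and $N=\bV_\kappa(\lambda')$. By Proposition \ref{affine},
$M\boxtimes N$ is Weyl--filtered, and $\Wh(M\boxtimes N)$ has dimension
$\dim E_\lambda\dim E_{\lambda'}$. By Lemmas \ref{free} and \ref{crit}, it is
enough to show that $\tau J'$ is onto.

Let $\varphi$ be a homogeneous functional on $\Wh(M\boxtimes N)$ which kills the
image. For $u\in C(M)$ and $v\in C(N)$ put
$\langle u,v\rangle=\varphi\tau(\cY(u,z)v)$. This is a finite sum of terms
$z^s(\log z)^k$, and such sums form an integral domain. Let $a$ be a current or a
ghost, and $n\ge1$. The Jacobi identity and (\ref{tau}) give
\begin{align*}
\langle a_{(-n)}u,v\rangle&=\delta_{n,1}\varepsilon(a)\langle u,v\rangle
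+\sum_{j\ge0}c_j\,z^{-n-j}\langle u,a_{(j)}v\rangle,\\
\langle u,a_{(-n)}v\rangle&=\delta_{n,1}\varepsilon(a)\langle u,v\rangle
+\sum_{j\ge0}c'_j\,z^{-n-j}\langle a_{(j)}u,v\rangle,
\end{align*}
with constants $c_j,c_j'$. Give currents degree $1$ and ghosts degree $\frac12$.
Then every term on the right has smaller total degree than the left side. By
induction, $\langle u,v\rangle$ is the value of $\langle\ ,\ \rangle$ on an element
of $(E_\lambda\otimes E_{\lambda'})[z^{-1}]$ with constant term
$\tau(u)\otimes\tau(v)$.

Now take for $u,v$ the cocycles of Lemma \ref{free}. On them $\langle u,v\rangle$
vanishes. We get a square homogeneous linear system for the values of
$\langle\ ,\ \rangle$ on a basis of $E_\lambda\otimes E_{\lambda'}$. Its matrix is
$1+O(z^{-1})$, so these values are zero. Hence $\langle\ ,\ \rangle=0$, and
$\varphi=0$.
\epf

Dually we have a functor $\check F$. Define a functor on the tilting objects of
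$\cE$ by
\[
\Phi(M\odot N)=F(M)\boxtimes\check F(N).
\]
The braiding of $\cW$--modules makes $\Phi$ monoidal. In particular, every
$\Phi(Z)$ is rigid, with dual $\Phi(Z^*)$.

We will need one explicit intertwining operator. Compose the maps of Lemma
\ref{free} with the Heisenberg intertwining operator
$\pi_\lambda\times\pi_{-\kappa\mu}\to\pi_{\lambda-\kappa\mu}$. This gives a
homomorphism
\begin{equation}\label{fock}
T_\lambda\boxtimes\check T_\mu\longrightarrow\pi_{\lambda-\kappa\mu}
\end{equation}
whose image contains the top vector. All powers of $z$ in this operator lie in
$-(\lambda,\mu)+\mathbb Z$.

\section{Frenkel--Zhu bimodules and the Steinberg modules}

Say that a $\cW$--module is {\em supported in} a $W$--stable set
$\Omega\subset\h^*$ if $\gamma\in\Omega$ for all its simple subquotients
$\bL(\gamma)$.

\begin{lemma}\label{support}
Let $\Omega$ be stable under $W$ and under translations by $P$. If a cofinite
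module $Y$ is supported in $\Omega$, then so is $F(M)\boxtimes Y$, for every
$\nabla$--filtered $M$.
\end{lemma}
\pf By right exactness we may assume that $F(M)=T_\lambda$. Let $X$ be the quotient
of $T_\lambda\boxtimes Y$ by its largest submodule supported in $\Omega$. Suppose
that $X\ne0$. The vectors of $Y$ killed by the intertwining operator into $X$ form
a proper submodule. In the quotient, choose a highest weight submodule $Y_1$. Its
highest weight $\gamma$ lies in $\Omega$. The coefficients of the operator on
$T_\lambda\times Y_1$ span a nonzero submodule $X_1\subset X$.

The top space of $X_1$ is a quotient of
$A(T_\lambda)\otimes_{A(\cW)}\mathbb C_\gamma$, where $A(T_\lambda)$ is the
Frenkel--Zhu bimodule (see \cite[\S2]{MY1}). By \cite[Theorem 8.1]{A2},
$A(T_\lambda)$ is the Whittaker reduction of the Harish-Chandra bimodule
$E_\lambda\otimes U(\g)$. By Kostant's theorem \cite{Ko}, the left and right central
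characters of this bimodule differ by an element of $P$, up to $W$. So $X_1$
contains a highest weight vector with highest weight in $\gamma+P\subset\Omega$. By
(\ref{link}), it generates a nonzero submodule of $X$ supported in $\Omega$. This
is a contradiction.
\epf

\begin{proposition}\label{stein}
Let $M\in\cU$ and $N\in\check\cU$ be indecomposable tilting modules, and let
$\nu,\nu'\in\Lambda_+$.
\begin{itemize}
\item[(a)] If $M$ or $N$ is not a Steinberg module, then $\Phi(M\odot N)$ has no
subquotient $\bL(\gamma)$ with $\gamma\in\Lambda$.
\item[(b)] $\Phi(\St_\nu\odot\cSt)\cong\bL(\nu)$ and
$\Phi(\St\odot\cSt_\nu)\cong\bL(\nu^*)$.
\item[(c)] $\Phi(\St_\nu\odot\cSt_{\nu'})$ is a finite direct sum of modules
$\bL(\gamma)$ with $\gamma\in\Lambda$.
\end{itemize}
\end{proposition}
\pf (a) Steinberg modules are simple, projective and injective. So if $M$ is not
one of them, all its factors $\nabla(\lambda)$ have $\lambda+\rho\notin\Lambda$. By
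Lemma \ref{class}, $F(M)$ is supported in the complement of $\kappa P^\vee$. By the
dual form of Lemma \ref{support}, so is $F(M)\boxtimes\check F(N)$. The case of $N$
is dual.

(b) By Lemma \ref{class}, $F(\St_\nu)$ is supported in $\kappa P^\vee$, and
$\check F(\cSt_{\nu'})$ in $P$. By Lemma \ref{support} and its dual form,
$\Phi(\St_\nu\odot\cSt_{\nu'})$ is supported in $P\cap\kappa P^\vee=\Lambda$. By
(\ref{fock}), it has $\bL(\nu-\nu')$ as a subquotient.

Let $X=\Phi(\St_\nu\odot\cSt)$. Lemma \ref{free}, (\ref{bound}) and (\ref{nahm})
give
\[
\limsup_{x\to1^-}\frac{\ch X}{\ch\cW}\le\dim\St_\nu\cdot\dim\cSt .
\]
By Proposition \ref{rank}, the subquotient $\bL(\nu)$ already attains this bound.
Any further simple subquotient has highest weight in $\Lambda$, and would add a
positive amount. So $X=\bL(\nu)$. The second isomorphism is dual.

(c) Since $\St_\nu$ is projective, it is a summand of
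$\St_\nu\otimes\St\otimes\St$. By (b), our module is therefore a summand of
\[
F(\St_\nu\otimes\St)\boxtimes\Phi(\St\odot\cSt_{\nu'})\cong
\Phi\bigl((\St_\nu\otimes\St\otimes\St_{\nu'^*})\odot\cSt\bigr).
\]
By (a) and (b), this is the direct sum of a finite semisimple module and a module
supported outside $\Lambda$. Our module is supported in $\Lambda$, so it lies in
the first summand.
\epf

\section{Fusion category and fusion ring}

\subsection{The functor $R$}

Put $\Sigma=\Phi(\bSt)=\bL(0)$. Let $\cK^+$ be the abelian category of subquotients
of the modules $\Phi(Z)$, with $Z$ tilting. By (Q1), it contains $\cK$. Every
indecomposable projective object of $\cU$ is a summand of some
$\St\otimes\St\otimes\nabla(\lambda)$. Hence $\Phi(B)\in\cK$ for every projective
$B\in\cE$.

Ind--objects of $\cE$ are the same as contravariant linear functors on its
projective objects. For any $\cW$--module $X$, define the ind--object $RX$ by
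\[
\Hom(B,RX)=\Hom_\cW(\Phi(B),X),\qquad B\ \mbox{projective}.
\]
The functor $R$ is left exact. For $Y$ cofinite and $Z$ tilting, rigidity of
$\Phi(Z)$ gives
\begin{equation}\label{proj}
R(Y\boxtimes\Phi(Z))\cong RY\otimes Z .
\end{equation}

\begin{lemma}\label{exact}
For projective $B$, the module $\Phi(B)$ is projective in $\cK^+$. Thus $R$ is
exact on $\cK^+$.
\end{lemma}
\pf Let $Y$ be a quotient of $\Phi(Z)$. By Proposition \ref{stein}, $\Phi(Z)$ is the
direct sum of a semisimple module supported in $\Lambda$ and a module supported
outside $\Lambda$. So every map $\Sigma\to Y$ lifts to $\Phi(Z)$.

The object $B$ is a summand of $\bSt\otimes Z'$, where $Z'=\bSt\otimes B$. A map
$\Sigma\boxtimes\Phi(Z')\to Y$ is the same as a map
$\Sigma\to Y\boxtimes\Phi(Z'^*)$, and the target is a quotient of
$\Phi(Z\otimes Z'^*)$. So every map $\Phi(B)\to Y$ lifts to $\Phi(Z)$. Finally, if
$N'\subset N\subset\Phi(Z)$, a lift of a map into $N/N'$ takes values in $N$. This
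proves the lemma.
\epf

Let $\hP$ be the right exact functor on $\cE$ which agrees with $\Phi$ on
projective objects. Let $\cD\subset\cK$ be the full subcategory of cokernels of
maps $\Phi(B')\to\Phi(B)$, with $B$ and $B'$ projective. By right exactness of
$\boxtimes$, the category $\cD$ is braided monoidal with unit $\hP(\one)$, and
$\hP:\cE\to\cD$ is monoidal. We have $\Hom(\hP(Z),X)=\Hom(Z,RX)$.

Put $\cA=R\cW$. By (\ref{proj}) and Lemma \ref{exact},
\[
R\hP(Z)\cong\cA\otimes Z\qquad\mbox{for all }Z\in\cE .
\]
For tilting $Z$ there is a natural monoidal map $\hP(Z)\to\Phi(Z)$, and $R$ makes
it an isomorphism. It follows that the restrictions of $\hP$ to $\cU\odot\one$ and
$\one\odot\check\cU$ are braided, since $F$ and $\check F$ are.

As for any monoidal functor on a rigid category (cf.\ \cite{BLV}),
$\cA=R\hP(\one)$ is an algebra, and
\begin{equation}\label{hom}
\Hom(\hP(Z),\hP(Z'))=\Hom(Z,\cA\otimes Z')=\Hom_\cA(\cA\otimes Z,\cA\otimes Z').
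\end{equation}
Thus every $RX$ is an $\cA$--module. By Lemma \ref{exact}, $R$ identifies $\cD$
with the category of finitely presented $\cA$--modules, and $\hP$ with the free
module functor.

\begin{lemma}\label{algebra}
There is a braided tensor equivalence $\iota:\Fr\to\check\Fr$, with
$\iota(D_\nu)=\check D_{\nu^*}$, such that $\cA\cong\cA_\iota$. The functor $\hP$ is
braided for the braiding twisted by (\ref{bichar}). Thus $R:\cD\to\cQ$ is a braided
monoidal equivalence.
\end{lemma}
\pf We first compute $\cA\otimes\bSt=R\Sigma$. Let $B$ be an indecomposable
projective object. By Proposition \ref{stein}(a), $\Hom(\Phi(B),\Sigma)=0$ unless
$B=\St_\nu\odot\cSt_{\nu'}$. In that case we move the rigid factor
$\hP(D_\nu\odot\one)$ of $\Phi(B)$ to the other side. Proposition \ref{stein}(b)
gives
\[
\Hom(\Phi(B),\Sigma)\cong
\Hom\bigl(\Phi(\St\odot\cSt_{\nu'}),\Phi(\St_{\nu^*}\odot\cSt)\bigr)
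=\Hom(\bL(\nu'^*),\bL(\nu^*)).
\]
Hence $\cA\otimes\bSt=\bigoplus_\nu\St_\nu\odot\cSt_\nu$.

Let $L(\lambda)\odot\check L(\mu)$ be a composition factor of $\cA$. The highest
weight of its product with $\bSt$ must be that of some $\St_\nu\odot\cSt_\nu$. So
the factor is $D_\nu\odot\check D_\nu$, and each of these occurs exactly once. There
are no extensions among them, by the K\"unneth formula and because simple modules in
$\cU$ and $\check\cU$ have no self--extensions. Therefore
\[
\cA\cong\bigoplus_\nu D_\nu\odot\check D_\nu .
\]

By (\ref{hom}), the restrictions of $\hP$ to $\cU\odot\one$ and
$\one\odot\check\cU$ are now fully faithful, and there is a nonzero map
\[
u:\hP(D_\nu\odot\one)\longrightarrow\hP(\one\odot\check D_{\nu^*}).
\]
Tensoring with $\bSt$ is exact and faithful. So by (\ref{proj}),
$u\boxtimes\Sigma$ is a nonzero map $\bL(\nu)\to\bL(\nu)$, hence an isomorphism. Then
$Ru$ is an isomorphism, and so is $u$. Thus $\Fr$ and $\check\Fr$ have the same image
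in $\cD$. This defines $\iota$, with a monoidal isomorphism
$\hP(M\odot N)\cong\hP(\one\odot(\iota M\otimes N))$ for $M\in\Fr$ and
$N\in\check\Fr$. As $\cA$ is a sum of such objects $M\odot N$, it is the algebra
$\cA_\iota$. By Lemma \ref{simples}, its finitely generated modules are finitely
presented.

It remains to compute the monodromy of $\hP(M\odot\one)$ with $\hP(\one\odot N)$. Let
$M$ and $N$ be simple. If the highest weight of $N$ is restricted, the product is
simple in $\cQ$ by Lemma \ref{simples}, so the monodromy is a scalar. If
$N\in\check\Fr$, it is a scalar by (Q2) and the existence of $\iota$. By (Q2) and the
hexagon axioms, it is a scalar for all tensor products of simple modules.

An indecomposable projective module is a summand of some
$\St\otimes\St\otimes L(\lambda)$. So the monodromy is also a scalar when $M$ and $N$
are indecomposable projective, and in this case the product is
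$F(M)\boxtimes\check F(N)$. Let $\lambda$ and $\mu$ be the highest weights of $M$ and
$N$. The product maps onto $T_\lambda\boxtimes\check T_\mu$, so (\ref{fock}) shows
that the scalar is $e^{-2\pi i(\lambda,\mu)}$. By naturality and right exactness, the
same formula holds for all $M$ and $N$ with weights in $\lambda+Q$ and $\mu+Q^\vee$.
This is the factor (\ref{bichar}).
\epf

\subsection{The kernel of $R$}

For an ideal $I\subset\cW$, let $IX$ be the span of the vectors $a_{(n)}v$ with
$a\in I$ and $v\in X$.

\begin{lemma}\label{kernel}
\begin{itemize}
\item[(a)] The image $I$ of the evaluation map $\Sigma\boxtimes\Sigma^*\to\cW$ is the
unique minimal nonzero ideal of $\cW$. If $IX=0$, then $RX=0$.
\item[(b)] If $Z$ is tilting and $K\subset\Phi(Z)$ is a submodule with $RK=0$, then
$K=0$.
\item[(c)] If $X\in\cK^+$ and $RX=0$, then $IX=0$.
\end{itemize}
\end{lemma}
\pf (a) Let $I'$ be a nonzero ideal. Since $\mathrm{gr}\,\cW$ is a domain,
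$\ch I'\ge x^n\ch\cW$ for some $n$. So $\ch(\cW/I')/\ch\cW\to0$ as $x\to1^-$. By
(\ref{bound}) and Proposition \ref{rank}, $\Sigma$ is not a $\cW/I'$--module. Since
$\Sigma$ is simple,
\[
(\cW/I')\boxtimes\Sigma=\Sigma/I'\Sigma=0 .
\]
The map $\Sigma\boxtimes\Sigma^*\to\cW/I'$ factors through
$(\cW/I')\boxtimes\Sigma\boxtimes\Sigma^*=0$. Hence $I\subset I'$, and clearly
$I\ne0$.

If $Y$ is cofinite and $IY=0$, then
$Y\boxtimes\Sigma\cong Y\boxtimes(\cW/I)\boxtimes\Sigma=0$. So $RY=0$ by
(\ref{proj}). The image of any map $\Phi(B)\to X$ is cofinite, so $RX=0$ whenever
$IX=0$.

(b) By (a) and Lemma \ref{exact}, every nonzero ideal $I'$ has $RI'=\cA\ne0$. Put
$X=\Phi(Z)$. By (\ref{proj}), $R$ kills the kernel of the surjection
$X\boxtimes X^*\to(X/K)\boxtimes X^*$. The image of this kernel under evaluation is an
ideal killed by $R$, so it is zero. Thus evaluation factors through
$(X/K)\boxtimes X^*$. By rigidity, the identity of $X$ factors through $X/K$.

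(c) Embed $X$ in a quotient $Y$ of some $\Phi(Z)$. Consider the surjections
\[
\Phi(Z\otimes\bSt)\longrightarrow Y\boxtimes\Sigma\longrightarrow(Y/X)\boxtimes\Sigma .
\]
The functor $R$ makes the second an isomorphism. It makes the first split, since
$RY\otimes\bSt$ is projective by Lemma \ref{simples}. By (\ref{hom}) we can write
$\Phi(Z\otimes\bSt)=X_1\oplus X_2$, where $X_2$ maps to zero and
$RX_1\cong RY\otimes\bSt$. By (b), $X_1\to(Y/X)\boxtimes\Sigma$ is injective. So the
second surjection is an isomorphism.

Consequently
$Y\boxtimes(\Sigma\boxtimes\Sigma^*)\cong(Y/X)\boxtimes(\Sigma\boxtimes\Sigma^*)$, and
the canonical intertwining operator into this module vanishes on $X$. Composing with
evaluation gives $IX=0$.
\epf

\subsection{The equivalence}

Let $\cK_I\subset\cK$ be the full subcategory of modules with $IX=0$.

\begin{theorem}\label{main}
Let $\g$ be a simple Lie algebra and let $\kappa\in\mathbb Q_{>0}$ be good.
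\begin{itemize}
\item[(a)] The functor $R:\cK\to\cQ$ is exact, with kernel $\cK_I$, and induces an
equivalence $\cK/\cK_I\simeq\cQ$.
\item[(b)] For cofinite $X,Y\in\cK$ there are natural isomorphisms
\[
RX\otimes_\cA RY\cong R(X\boxtimes Y),
\]
compatible with the associativity and the braiding. Moreover,
\[
RT_\lambda\cong\cA\otimes(\nabla(\lambda)\odot\one),\qquad
R\check T_\mu\cong\cA\otimes(\one\odot\check\nabla(\mu)).
\]
\item[(c)] The functor $R$ has a fully faithful left adjoint $\Theta$, which takes
values in cofinite modules and preserves tensor products and braidings. It sends
projective objects of $\cQ$ to rigid modules which are projective in $\cK$.
\end{itemize}
In particular, if $\cW$ is simple, then $\cK$ and $\cQ$ are equivalent braided tensor
categories.
\end{theorem}
\pf Let $\Theta:\cQ\to\cD$ be the inverse of the equivalence in Lemma \ref{algebra}.
It is left adjoint to $R$, and it sends projective objects to summands of modules
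$\Phi(B)$. With Lemma \ref{exact}, this proves (c).

If $X$ is a subquotient of $\Phi(Z)$, then $RX$ is a subquotient of $\cA\otimes Z$, so
it lies in $\cQ$. An exact functor with a fully faithful left adjoint identifies its
target with the quotient by its kernel. By Lemma \ref{kernel} the kernel is $\cK_I$.
This proves (a).

For (b), let $Y\in\cK$ be cofinite. The counit $\Theta RY\to Y$ becomes an isomorphism
under $R$. Its cokernel is therefore killed by $I$, and
$\Theta RY\boxtimes\Sigma\to Y\boxtimes\Sigma$ is onto. The source is
$\Theta(RY\otimes\bSt)$, a summand of some $\Phi(B)$, and $R$ kills the kernel. By Lemma
\ref{kernel}(b), the map is an isomorphism. It follows that
\[
\Theta RX\boxtimes\Theta RY\longrightarrow X\boxtimes Y
\]
becomes an isomorphism after fusion with $\Sigma$. By (\ref{proj}), it becomes one under
$R$. This gives the required isomorphisms, and the compatibilities follow from those of
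$\Theta$ by naturality.

By (Q1), $\nabla(\lambda)$ has a presentation by tilting modules with
$\nabla$--filtered kernels. Applying $F$ and then $R$ gives the formula for
$RT_\lambda$. The formula for $R\check T_\mu$ is dual.

If $\cW$ is simple, then $I=\cW$, so $\cK_I=0$ and $\cK=\cD$.
\epf

For a character $\xi\in\mathbb Z[P^\vee]$, let $\xi^{[-\kappa]}$ be its image under
$e^\mu\mapsto e^{-\kappa\mu}$.

\begin{corollary}\label{ring}
The simple modules in $\cK$ on which $I$ acts nontrivially correspond bijectively to the
pairs $(\lambda,\mu)\in P_+\times P^\vee_+$ with $\mu$ restricted. The assignment
\[
(\lambda,\mu)\ \longmapsto\ \ch L(\lambda)\cdot(\ch\check L(\mu))^{[-\kappa]}
\]
identifies the fusion ring of $\cK/\cK_I$ with the subring of
$\mathbb Z[P+\kappa P^\vee]$ generated by $\mathbb Z[P]^W$ and
$\mathbb Z[\kappa P^\vee]^W$. The Kac modules $T_\lambda$ and $\check T_\mu$ go to the
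Weyl characters $\ch E_\lambda$ and $(\ch\check E_\mu)^{[-\kappa]}$.
\end{corollary}
\pf The quotient functor $R$ sends the simple modules outside $\cK_I$ to pairwise
non--isomorphic simple objects. Every simple object arises in this way: apply $\Theta$
to its projective cover and take a simple quotient. Now Lemma \ref{simples} gives the
labels.

The map $M\odot N\mapsto\ch M\cdot(\ch N)^{[-\kappa]}$ is a ring homomorphism which takes
the same value on $D_\nu\odot\one$ and on $\one\odot\check D_{\nu^*}$. So it descends to
$\cQ$, and its image is the stated subring. It is injective, because the highest weights
$\lambda+\kappa\mu^*$, with $\mu$ restricted, are pairwise distinct.
\epf

\begin{remark}
{\em For $\g={\mathfrak{sl}}_2$ and $\kappa=p/q$ in lowest terms, $\cW$ is the universal
Virasoro algebra of central charge $13-6\frac pq-6\frac qp$. The fusion ring is
$\mathbb Z[X,Y]/(C_p(X)-C_q(Y))$, where $C_n(z+z^{-1})=z^n+z^{-n}$. For $p=q=1$ the
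algebra is simple, and we recover the fusion ring of \cite{M1}.}
\end{remark}

\section{Future work and open problems}
\begin{itemize}
\item Extend Theorem \ref{main} to the principal $\cW$--superalgebras of
${\mathfrak{osp}}(1|2n)$. The case $n=1$ is the Neveu--Schwarz algebra, which is not
covered here.
\item Find the highest weight of the simple $\cW$--module labelled by $(\lambda,\mu)$.
Proposition \ref{stein} does this for the Steinberg labels.
\item Describe $\cK_I$, which the quotient discards, and the cofinite modules lying
outside $\cK$.
\end{itemize}

\begin{thebibliography}{FGST}
\small
\bibitem[AFO]{AFO} M. Aganagic, E. Frenkel and A. Okounkov, Quantum $q$--Langlands
correspondence, {\em Trans. Moscow Math. Soc.} {\bf 79} (2018).
\bibitem[APW]{APW} H. H. Andersen, P. Polo and K. Wen, Representations of quantum
algebras, {\em Invent. Math.} {\bf 104} (1991).
\bibitem[A1]{A1} T. Arakawa, Representation theory of $\cW$--algebras, {\em Invent.
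Math.} {\bf 169} (2007).
\bibitem[A2]{A2} T. Arakawa, Rationality of $W$--algebras: principal nilpotent cases,
{\em Ann. of Math.} {\bf 182} (2015).
\bibitem[AF]{AF} T. Arakawa and E. Frenkel, Quantum Langlands duality of
representations of $\cW$--algebras, arXiv:1807.01536.
\bibitem[AL]{AL} T. Arakawa and H. Li, The Aganagic--Frenkel--Okounkov conjecture at
irrational levels, arXiv:2612.23968.
\bibitem[AG]{AG} S. Arkhipov and D. Gaitsgory, Differential operators on the loop group
via chiral algebras, {\em IMRN} (2002).
\bibitem[BLV]{BLV} A. Brugui\`eres, S. Lack and A. Virelizier, Hopf monads on monoidal
categories, {\em Adv. Math.} {\bf 227} (2011).
\bibitem[CDN]{CDN} T. Creutzig, G. Dhillon and S. Nakatsuka, The Kazhdan--Lusztig
category of $W$--algebras of simply-laced Lie algebras at irrational levels,
arXiv:2603.04667.
\bibitem[CJ+]{CJ} T. Creutzig, C. Jiang, F. Orosz Hunziker, D. Ridout and J. Yang,
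Tensor categories arising from the Virasoro algebra, {\em Adv. Math.} {\bf 380} (2021).
\bibitem[CM+]{CM} T. Creutzig, R. McRae, F. Orosz Hunziker and J. Yang, $N=1$ super
Virasoro tensor categories, arXiv:2412.18127.
\bibitem[FF]{FF} B. Feigin and E. Frenkel, Duality in $W$--algebras, {\em IMRN} (1991).
\bibitem[FGST]{FGST} B. Feigin, A. Gainutdinov, A. Semikhatov and I. Tipunin,
Logarithmic extensions of minimal models: characters and modular transformations,
{\em Nucl. Phys. B} {\bf 757} (2006).
\bibitem[FG]{FG} J. Flake and J. Gruber, Monoidal Ringel duality and monoidal highest
weight envelopes, arXiv:2512.19558.
\bibitem[FB]{FB} E. Frenkel and D. Ben-Zvi, {\em Vertex algebras and algebraic curves},
2nd ed., AMS, 2004.
\bibitem[GRW]{GRW} M. Gaberdiel, I. Runkel and S. Wood, Fusion rules and boundary
conditions in the $c=0$ triplet model, {\em J. Phys. A} {\bf 42} (2009).
\bibitem[GN]{GN} T. Gannon and C. Negron, Quantum $SL(2)$ and logarithmic vertex
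operator algebras at $(p,1)$--central charge, arXiv:2104.12821.
\bibitem[H]{H} Y.-Z. Huang, $C_1$--cofiniteness and vertex algebraic tensor categories,
preprint, 2025.
\bibitem[KT]{KT} M. Kashiwara and T. Tanisaki, Characters of irreducible modules with
non-critical highest weights over affine Lie algebras, in {\em Representations and
quantizations}, Beijing, 2000.
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie
algebras I--IV, {\em J. Amer. Math. Soc.} {\bf 6} (1993), {\bf 7} (1994).
\bibitem[Ko]{Ko} B. Kostant, On the tensor product of a finite and an infinite
dimensional representation, {\em J. Funct. Anal.} {\bf 20} (1975).
\bibitem[Li]{Li} H. Li, Abelianizing vertex algebras, {\em Comm. Math. Phys.} {\bf 259}
(2005).
\bibitem[L1]{L1} G. Lusztig, Singularities, character formulas, and a $q$--analog of
weight multiplicities, {\em Ast\'erisque} {\bf 101--102} (1983).
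\bibitem[L2]{L2} G. Lusztig, {\em Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[L3]{L3} G. Lusztig, Monodromic systems on affine flag manifolds, {\em Proc.
Roy. Soc. London A} {\bf 445} (1994).
\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of moderate growth
and applications to vertex operator algebras, arXiv:2611.17732.
\bibitem[MS]{MS} R. McRae and V. Sopin, Fusion and (non)-rigidity of Virasoro Kac
modules in logarithmic minimal models at $(p,q)$--central charge, 2023.
\bibitem[MY1]{MY1} R. McRae and J. Yang, Structure of Virasoro tensor categories at
central charge $13-6p-6p^{-1}$ for integers $p>1$, arXiv:2011.02170.
\bibitem[MY2]{MY2} R. McRae and J. Yang, The non-semisimple Kazhdan--Lusztig category
for affine ${\mathfrak{sl}}_2$ at admissible levels, arXiv:2312.01088.
\bibitem[M1]{M1} A. Milas, Fusion rings for degenerate minimal models, {\em J. Algebra}
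{\bf 254} (2002).
\bibitem[M2]{M2} A. Milas, Vertex operator superalgebra structure for degenerate minimal
models: Neveu--Schwarz algebra, arXiv preprint, 2001.
\bibitem[Mi]{Mi} M. Miyamoto, $C_1$--cofiniteness and fusion products of vertex operator
algebras, in {\em Conformal field theories and tensor categories}, Springer, 2014.
\bibitem[N1]{N1} C. Negron, Revisiting the Steinberg representation at arbitrary roots
of $1$, arXiv:2306.14453.
\bibitem[N2]{N2} C. Negron, Quantum Frobenius and modularity for quantum groups at
arbitrary roots of $1$, arXiv:2311.13797.
\bibitem[Pa]{Pa} J. Paradowski, Filtrations of modules over the quantum algebra,
{\em Proc. Sympos. Pure Math.} {\bf 56} (1994).
\bibitem[TW]{TW} A. Tsuchiya and S. Wood, On the extended $W$--algebra of type
${\mathfrak{sl}}_2$ at positive rational level, {\em IMRN} (2015).
\bibitem[X]{X} S. Xu, Exactness and Drinfeld--Sokolov realization of the McRae--Yang
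tensor functors, arXiv:2608.13869.
\bibitem[Zh]{Zh} L. Zhang, Vertex tensor category structure on a category of
Kazhdan--Lusztig, {\em New York J. Math.} {\bf 14} (2008).
\bibitem[Z]{Z} M. Zhu, Vertex operator algebras associated to modified regular
representations of affine Lie algebras, {\em Adv. Math.} {\bf 219} (2008).
\end{thebibliography}

\end{document}
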